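\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^n_+}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Set Smoothness Yields Sharp Semiconcavity\\ for Bellman Equations without Smooth Square Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

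\begin{document}
\maketitle

\begin{abstract}
The value function of a controlled degenerate diffusion is generally nonsmooth, and semiconcavity is the basic second-order estimate that survives. The Bellman equation involves only the diffusion matrices $a=\sigma\sigma^T$. Yet the known theorems require a smooth factor $\sigma$, and even a $C^\infty$ matrix may have no differentiable factor. For linear equations, Oleinik showed in the 1960s that two derivatives of $a$ are enough. We determine the corresponding threshold for Bellman equations. Diffusion matrices of class $C^{3,1}$ give a semiconcave solution, in every dimension and under arbitrary degeneracy, and this is false for $C^{3,\theta}$ with any $\theta<1$. More generally, for $1<\beta\le2$, regularity of order $2\beta$ for $a$ gives one-sided regularity of order $\beta$ for the solution, and this order is optimal. Under weak nondegeneracy, $C^{1,1}$ coefficients already give two-sided bounds on second derivatives. Our tool is \emph{set smoothness}, which Chen, Li and So introduced for bilevel optimization. We prove that the set of all factors of $a(x)$ varies smoothly in their sense, even when no single factor does.
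\end{abstract}

\section{Introduction}

In stochastic optimal control, a controller steers a diffusion $dX_s=b^{\alpha_s}(X_s)\,ds+\sigma^{\alpha_s}(X_s)\,dW_s$ by choosing actions $\alpha_s$ in a set $\cA$. The aim is to minimize a running cost $f^\alpha$ and a final cost $g$, discounted at a rate $\lambda\ge0$. With $a^\alpha:=\sigma^\alpha(\sigma^\alpha)^T$, the optimal cost solves the \emph{Bellman equation}
\begin{equation}\label{eq:hjb}
\partial_tu+\lambda u=\inf_{\alpha\in\cA}\Big\{\tfrac12\tr\big(a^\alpha(x)D^2u\big)+b^\alpha(x)\cdot Du+f^\alpha(x)\Big\}
\ \text{ in }(0,\infty)\times\R^n,\qquad u(0,\cdot)=g.
\end{equation}
If the matrices $a^\alpha$ are singular, $u$ may have kinks however smooth the data are. The substitute for smoothness is \emph{semiconcavity}, called weak concavity in optimization:
\[
u(t,x+h)+u(t,x-h)-2u(t,x)\le C|h|^2 .
\]
This estimate underlies the regularity theory of Krylov \cite{Kr80} and Lions \cite{Li83} for degenerate Bellman equations, as well as the theory of weak solutions of degenerate mean field games \cite{CSS}.

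The classical theorems assume that the factors $\sigma^\alpha$ have bounded second derivatives \cite{Kr80,Li83,IL,FS}. The same hypothesis appears in later work on bounded domains \cite{Zh}, mean field games \cite{CSS} and control in Hilbert spaces \cite{FSW}. Mou \cite{Mou} allows $\sigma^\alpha\in C^{1,\beta-1}$ and obtains the bound $C|h|^\beta$. These are conditions on an object that does not appear in \eqref{eq:hjb}. The linear theory has no such defect: Oleinik's theorem bounds $D^2u$ in terms of two derivatives of $a$, for any degeneracy (see \cite{OR} and \cite[Sec.~3.2]{SV}).

One may try to close the gap by constructing a good factor. If $a\in C^{1,1}$, then $a^{1/2}$ is Lipschitz \cite{Fr,PS}, but this gives only first-order estimates. By the Fefferman--Phong decomposition \cite{FP}, a scalar or diagonal $a\in C^{3,1}$ has a $C^{1,1}$ factor. Krylov \cite{Kr08} constructs Lipschitz factors of a special form for matrices with values in a polyhedron. Korobenko and Sawyer \cite{KS} construct smoother factors under differential inequalities on the entries, and they also give matrices with no $C^{1,\theta}$ factor. In fact, a polynomial matrix may have no differentiable factor, whatever the number of columns (Example~\ref{ex:choi}). Conditions stated on the equation itself are known for first-order control problems \cite{CW} and for the different question of preserving exact convexity \cite{JT,LM}.

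Thus the following question is left open by the linear and nonlinear theories. We have not seen it stated as a formal conjecture, but to our knowledge it is unanswered even for $C^\infty$ coefficients.
\begin{center}
\bf Does smoothness of the diffusion matrices alone make the solution\\ of a degenerate Bellman equation semiconcave, and how much is needed?
\end{center}

Neither classical method answers it. Oleinik's argument controls the whole Hessian, and in \eqref{eq:hjb} the Hessian may be unbounded from below. The argument from control theory is one-sided, but it differentiates $\sigma$.

\textbf{Our Contributions.} We answer both parts of the question.
\begin{enumerate}[label=(\roman*)]
\item If the $a^\alpha$ are bounded in $C^{3,1}$ and the other data in $C^{1,1}$, then $u$ is semiconcave. No condition on rank or structure is needed. More generally, H\"older regularity of order $2\beta\in(2,4]$ for $a^\alpha$ gives the bound $C|h|^\beta$ (Theorem~\ref{th:main}).
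\item The order $\beta$ is optimal in every case, already with two controls in the plane (Proposition~\ref{pr:sharp}). In particular, Oleinik's theorem does not extend to general Bellman equations, and $C^{3,1}$ is the exact threshold in the H\"older scale.
\item Oleinik's theorem does extend to weakly nondegenerate Bellman equations. There, $C^{1,1}$ data give bounded $\partial_tu$ and $D^2u$ (Theorem~\ref{th:two}). The classical result \cite{Kr80,Li83} needs $\sigma^\alpha\in C^{1,1}$.
\end{enumerate}

The guiding idea is due to Chen, Li and So \cite{CLS}. They observed that weak concavity of a minimum over a moving set does not require a smooth selection of that set. It suffices that each point over a midpoint be nearly the average of two nearby points over the endpoints, a property they call set smoothness. We apply this idea to the set of all factors of $a(x)$.

Our main technical result is that this set is set smooth (Theorem~\ref{th:root}). The property involves only three collinear points, and in one variable every nonnegative matrix polynomial has a polynomial factor. The obstruction to factoring in several variables is therefore never met. To pass from set smoothness to semiconcavity (Theorem~\ref{th:imp}), we adapt the tripling of variables of Ishii and Lions \cite{IL}, with the H\"older test function used in \cite{Mou}.

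\paragraph{Organization.} Sec.~\ref{sec:pre} states the assumptions and the tools that we cite. Sec.~\ref{sec:set} establishes set smoothness of the factors, derives semiconcavity, and shows optimality. Sec.~\ref{sec:two} treats weakly nondegenerate equations, and Sec.~\ref{sec:con} discusses what remains. The longer proofs are in the appendices.

\paragraph{Notation.} We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $\Sp$ for the positive semidefinite $n\times n$ matrices. For $s=k+\theta$ with $k$ an integer and $\theta\in(0,1]$, let $\cC^s:=C^{k,\theta}$. Its norm $\|w\|_s$ is the largest of $\sup|D^jw|$, $0\le j\le k$, and the $\theta$-H\"older seminorm of $D^kw$. Thus $\cC^2=C^{1,1}$ and $\cC^4=C^{3,1}$. For a triple $(z_0,z_1,z_2)$ in a vector space, put
\[
\Delta_1z:=z_1-z_2,\qquad \Delta_2z:=z_1+z_2-2z_0 .
\]
The closed parabolic super- and subjets $\overline{\mathcal P}^{2,\pm}u$ are those of \cite[Sec.~8]{CIL}.

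\section{Preliminaries}\label{sec:pre}

The set $\cA$ is arbitrary and nonempty, and each $a^\alpha$ maps $\R^n$ to $\Sp$. We work under one of two assumptions.

\begin{assumption}[Arbitrary Degeneracy]\label{as:one}
There are $\beta\in(1,2]$ and $K\ge1$ such that, for all $\alpha\in\cA$:
\begin{enumerate}[label=(A\arabic*).,leftmargin=3.2em]
\item $\|a^\alpha\|_{2\beta}\le K$.
\item $\|b^\alpha\|_\beta$, $\|f^\alpha\|_\beta$ and $\|g\|_\beta$ are at most $K$.
\end{enumerate}
\end{assumption}

\begin{assumption}[Weak Nondegeneracy]\label{as:two}
There are $K\ge1$ and $\nu>0$ such that:
\begin{enumerate}[label=(B\arabic*).,leftmargin=3.2em]
\item $\|a^\alpha\|_2$, $\|b^\alpha\|_2$, $\|f^\alpha\|_2$ and $\|g\|_2$ are at most $K$ for all $\alpha\in\cA$.
\item $\sup_\alpha\xi^Ta^\alpha(x)\xi\ge\nu|\xi|^2$ for all $x,\xi\in\R^n$.
\end{enumerate}
\end{assumption}

Condition (B2) is the usual one \cite{Kr80,Li83}. It allows every $a^\alpha$ to be singular everywhere. Under either assumption the roots $(a^\alpha)^{1/2}$ are uniformly Lipschitz \cite{Fr,PS}, so the standard viscosity theory applies.

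\begin{fact}[Well-posedness; cf.\ \cite{CIL,FS,Kr87,Wa}]\label{fa:well}
Under Assumption~\ref{as:one} or (B1), problem \eqref{eq:hjb} has a unique continuous viscosity solution that is bounded on each strip $[0,T]\times\R^n$. The comparison principle holds, and viscosity solutions are stable under locally uniform limits. If also $a^\alpha\succeq\varepsilon I$ for some $\varepsilon>0$ and all $\alpha$, then $\partial_tu$, $Du$ and $D^2u$ exist and are continuous for $t>0$ (the Evans--Krylov theorem).
\end{fact}

We measure Lipschitz continuity and semiconcavity with a single quantity.

\begin{definition}[Three-point Constant; cf.\ \cite{IL,Mou}]
For $\beta\in(1,2]$, a triple $\bx=(x_0,x_1,x_2)$ in $\R^n$, and $w:\R^n\to\R$, let
\[
\psi(\bx):=\big(|\Delta_1x|^{2\beta}+|\Delta_2x|^2\big)^{1/2},\qquad
[w]_\beta:=\sup_{\psi(\bx)>0}\frac{w(x_1)+w(x_2)-2w(x_0)}{\psi(\bx)} .
\]
\end{definition}

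\begin{lemma}\label{le:semi}
\begin{enumerate}[label={\rm(\roman*)}]
\item If $[w]_\beta\le M$, then $w$ is $M$-Lipschitz and $w(x+h)+w(x-h)-2w(x)\le4M|h|^\beta$.
\item If $w$ is vector-valued and $\|w\|_\beta\le K$, then $|w(x+h)+w(x-h)-2w(x)|\le2K|h|^\beta$ and $|w(x_1)+w(x_2)-2w(x_0)|\le2K\psi(\bx)$.
\end{enumerate}
\end{lemma}

For $a\in\Sp$, we consider the set of its factors with $2n$ columns,
\[
\Sigma(a):=\{\sigma\in\R^{n\times2n}:\ \sigma\sigma^T=a\}.
\]
This set is a single orbit of the orthogonal group, and it obeys an error bound with exponent $1/2$.

\begin{lemma}[H\"older Error Bound]\label{le:eb}
Let $a\in\Sp$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $\sigma,\sigma'\in\Sigma(a)$, then $\sigma'=\sigma O$ for some orthogonal $2n\times2n$ matrix $O$.
\item For every $Y\in\R^{n\times2n}$ there is $\sigma\in\Sigma(a)$ with $|Y-\sigma|\le\sqrt n\,\|YY^T-a\|^{1/2}$.
\end{enumerate}
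\end{lemma}

Our last tool is the real form of the matrix Fej\'er--Riesz theorem on the line.

\begin{fact}[Factorization in One Variable; cf.\ \cite{Ja,CLR}]\label{fa:fr}
Let $P$ be a real symmetric $n\times n$ matrix polynomial of degree at most $2d$, with $P(t)\succeq0$ for all $t\in\R$. Then $P=QQ^T$ for a real $n\times2n$ matrix polynomial $Q$ of degree at most $d$.
\end{fact}

\section{Uncovering the Smoothness of Square Roots}\label{sec:set}

This section shows that $x\mapsto\Sigma(a(x))$ has the structure needed for semiconcavity. We use the midpoint form of \cite[Definition~3]{CLS}, with a H\"older exponent in place of the exponent $2$.

\begin{mdframed}
\begin{definition}[Set Smoothness of Order $\beta$]\label{def:set}
A map $\cY$ from $\R^n$ to the nonempty subsets of a Euclidean space is \emph{$(\beta,L)$-smooth} if, for all $x,h\in\R^n$ and $y\in\cY(x)$, one can find $y_\pm\in\cY(x\pm h)$ with
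\begin{equation}\label{eq:set}
|y_++y_--2y|\le L|h|^\beta,\qquad |y_+-y_-|\le L|h| .
\end{equation}
\end{definition}
\end{mdframed}

A family of functions bounded in $\cC^\beta$ defines such a map. However, $y_\pm$ may depend on $h$ in any way, so they need not lie on a smooth branch. The next example shows why this freedom is needed.

\begin{example}[A smooth matrix with no differentiable factor]\label{ex:choi}
For $z\in\R^3$, let
\[
a_*(z):=\begin{pmatrix}z_1^2+2z_2^2&-z_1z_2&-z_1z_3\\-z_1z_2&z_2^2+2z_3^2&-z_2z_3\\-z_1z_3&-z_2z_3&z_3^2+2z_1^2\end{pmatrix}.
\]
Choi \cite{Ch} proved that $\xi^Ta_*(z)\xi$ is nonnegative but is not a sum of squares of bilinear forms. Let $a$ be $a_*$ times a nonnegative smooth cutoff that equals $1$ near the origin. Suppose that $a=\sigma\sigma^T$, where $\sigma$ has any number of columns and is differentiable at $0$. Then $\sigma(0)=0$, so
\[
\xi^Ta_*(z)\xi=\lim_{t\to0}t^{-2}|\sigma(tz)^T\xi|^2=|(D\sigma(0)z)^T\xi|^2 .
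\]
This is a sum of squares of bilinear forms, a contradiction. Hence no theorem that requires a differentiable factor applies to this $C^\infty$ matrix.
\end{example}

We first show that set smoothness of the coefficients is all that semiconcavity requires. For $y=(\sigma,b,f)\in\R^{n\times N}\times\R^n\times\R$, put
\[
\ell(y;p,X):=\tfrac12\tr(\sigma\sigma^TX)+b\cdot p+f .
\]

\begin{theorem}[Set Smoothness Implies Semiconcavity]\label{th:imp}
Let $\beta\in(1,2]$ and $L\ge1$. Let $\cK:\R^n\rightrightarrows\R^{n\times N}\times\R^n\times\R$ be $(\beta,L)$-smooth, with all values in the ball of radius $L$. Let $u$ be a bounded continuous viscosity solution on $[0,T]\times\R^n$ of
\[
\partial_tu+\lambda u=\inf_{y\in\cK(x)}\ell(y;Du,D^2u),
\]
with $[u(0,\cdot)]_\beta<\infty$. Then, with $\Lambda:=28L^2$,
\[
[u(t,\cdot)]_\beta\le e^{(\Lambda-\lambda)t}[u(0,\cdot)]_\beta+2L\int_0^te^{(\Lambda-\lambda)s}\,ds\qquad(0\le t\le T).
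\]
\end{theorem}

This is a dynamic counterpart of \cite[Theorem~1]{CLS}, and it contains the classical case $\sigma^\alpha\in\cC^\beta$. The main step is to verify its hypothesis from the regularity of $a$ alone.

\begin{theorem}[Square Roots Are Set Smooth]\label{th:root}
Let $\beta\in(1,2]$ and $K\ge1$, and let $a:\R^n\to\Sp$ satisfy $\|a\|_{2\beta}\le K$. Then $x\mapsto\Sigma(a(x))$ is $(\beta,41\sqrt n\,K)$-smooth.
\end{theorem}

\paragraph{Proof idea (why the order doubles).}
Projecting a factor of $a(x)$ onto the two neighbouring sets need not give \eqref{eq:set}. For $a(z)=z^2$ and $x=0$, both projections may land on the same side, and the error is then of order $|h|$. A mismatch of this kind is removed in \cite{CLS} by adding back a residual before projecting, and the proof then uses a linear error bound. Here only Lemma~\ref{le:eb} is available. To reach a distance of order $|h|^\beta$, we must first solve $\sigma\sigma^T=a$ up to an error of order $|h|^{2\beta}$.

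Write $h=\rho e$ with $|e|=1$, and let $T(t)$ be the Taylor polynomial of $a(x+te)$. It is accurate enough, but it may fail to be nonnegative. We therefore replace the discarded remainder by two positive terms:
\[
\boxed{\quad P(t):=T(t)+K\rho^{2\beta-2}t^2I+102K^2t^4\big(a(x)+\rho^{4-2\beta}I\big)^{-1}.\quad}
\]
This polynomial is nonnegative on the whole line, so it has a factor $A+tB+t^2C$. Projecting the values of that factor at $t=\pm\rho$ gives the first inequality in \eqref{eq:set}. The second inequality needs $B$ to stay bounded as $\rho\to0$. The matrix weight in the quartic term ensures this, because it makes $C$ small in the directions where $A$ is large.

\begin{remark}
The set $\Sigma(a(x))$ solves the parametric problem $\min_\sigma|\sigma\sigma^T-a(x)|^2$. It is nonconvex, and a uniform linear error bound fails near points where the rank of $a$ drops. Theorem~\ref{th:root} therefore lies outside the scope of \cite[Theorem~2]{CLS}. Together with Example~\ref{ex:choi}, it also shows that a set-smooth map may have no differentiable selection.
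\end{remark}

The two theorems combine into our main result.

\begin{theorem}[Semiconcavity from the Diffusion Matrices]\label{th:main}
Let Assumption~\ref{as:one} hold, and put $L:=45\sqrt n\,K$ and $\Lambda:=28L^2$.
\begin{enumerate}[label={\rm(\roman*)}]
\item The solution of \eqref{eq:hjb} satisfies, for all $t\ge0$ and $x,h\in\R^n$,
\[
u(t,x+h)+u(t,x-h)-2u(t,x)\le8(K+Lt)\,e^{\Lambda t}\,|h|^\beta .
\]
\item If $\lambda>\Lambda$, then every bounded continuous time-independent solution $v$ of the equation in \eqref{eq:hjb} satisfies $[v]_\beta\le2L/(\lambda-\Lambda)$.
\end{enumerate}
In particular, $u(t,\cdot)$ is semiconcave when the $a^\alpha$ are bounded in $C^{3,1}$ and $b^\alpha,f^\alpha,g$ in $C^{1,1}$.
\end{theorem}

\begin{proof}
Let
\[
\cK(x):=\{(\sigma,b^\alpha(x),f^\alpha(x)):\ \alpha\in\cA,\ \sigma\in\Sigma(a^\alpha(x))\}.
\]
The equation in Theorem~\ref{th:imp} is then the one in \eqref{eq:hjb}, and $\cK$ is bounded by $\sqrt{nK}+2K\le L$. Given a point of $\cK(x)$, keep its index $\alpha$ and choose $\sigma_\pm$ by Theorem~\ref{th:root}. By Lemma~\ref{le:semi}(ii), the components $b^\alpha$ and $f^\alpha$ add at most $4K$ to the constant in \eqref{eq:set}. Hence $\cK$ is $(\beta,L)$-smooth. Since $[g]_\beta\le2K$, part (i) follows from Theorem~\ref{th:imp} and Lemma~\ref{le:semi}(i).

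For (ii), let $u$ solve \eqref{eq:hjb} with $g=0$. Theorem~\ref{th:imp} gives $[u(t,\cdot)]_\beta\le2L/(\lambda-\Lambda)$, and comparison gives $|u(t,\cdot)-v|\le e^{-\lambda t}\sup|v|$. Now let $t\to\infty$.
\end{proof}

Half of the regularity of $a$ is lost in Theorem~\ref{th:main}. This loss cannot be avoided, even if all the other data are smooth.

\begin{proposition}[Optimality]\label{pr:sharp}
Let $\beta\in[1,2]$, $n=2$, $\cA=\{+,-\}$, $\lambda=0$, $b^\pm=0$, $g=0$ and $f^\pm(z)=\pm\sin z_2$. There are a matrix $a^+=a^-\in\cC^{2\beta}$, points $z^{(j)}$ and vectors $h^{(j)}\to0$ such that, for every $t>0$,
\[
\lim_{j\to\infty}\frac{u(t,z^{(j)}+h^{(j)})+u(t,z^{(j)}-h^{(j)})-2u(t,z^{(j)})}{|h^{(j)}|^\beta}>0 .
\]
\end{proposition}

Taking $2\beta=3+\theta$ shows that $C^{3,\theta}$ does not give semiconcavity for any $\theta<1$. Taking $\beta=1$ shows that under Oleinik's hypothesis the second differences need not even be bounded above by $o(|h|)$.

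\section{Recovering Two-sided Estimates}\label{sec:two}

In Proposition~\ref{pr:sharp}, no control produces noise in the direction $z_1$. Assumption (B2) rules this out, and under it two derivatives of the coefficients are again enough.

\begin{theorem}[Oleinik's Estimate for Bellman Equations]\label{th:two}
Under Assumption~\ref{as:two}, there is a constant $C=C(n,K,\lambda,\nu)$ such that the solution of \eqref{eq:hjb} satisfies
\[
|\partial_tu|\le C,\qquad |Du|+\|D^2u\|\le Ce^{Ct}\qquad\text{a.e.\ in }(0,\infty)\times\R^n,
\]
where the derivatives are taken in the sense of distributions.
\end{theorem}

For $a\in C^{1,1}$, the map $\Sigma(a(\cdot))$ need not be set smooth, and the proof uses a relaxed version. We find factors that lie exactly on a line, but whose squares exceed $a(x\pm h)$ by a nonnegative matrix of size $|h|^2$. The cost of this excess is controlled by a lower bound on $D^2u$. Under (B2), that lower bound is linear in the upper bound being proved, so the estimate closes. Details are in Appendix~\ref{app:two}.

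\section{Conclusion and Discussion}\label{sec:con}

We have shown that second-order estimates for degenerate Bellman equations follow from conditions on the diffusion matrices alone. The sharp H\"older condition for semiconcavity is $C^{3,1}$, and $C^{1,1}$ suffices under weak nondegeneracy. In both cases, factors chosen at three points replace a smooth square root.

Our results concern bounded, time-independent coefficients on the whole space. Extending them to Dirichlet problems would require boundary estimates, which we have not studied. Also, Proposition~\ref{pr:sharp} gives optimality for classes of coefficients. We do not claim that set smoothness is necessary for an individual equation, and it would be useful to know how close it comes.

\appendix

\section{Proofs for Sec.~\ref{sec:pre}}

\subsection{Proof of Lemma~\ref{le:semi}}

For (i), use the triples $(x_0,x_1,x_1)$ and $(x,x+h,x-h)$. On them, $\psi$ equals $2|x_1-x_0|$ and $2^\beta|h|^\beta$, respectively.

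For (ii), Taylor's formula gives $|w(x\pm h)-w(x)\mp Dw(x)h|\le K|h|^\beta$, which proves the first bound. Apply that bound at $\bar x:=(x_1+x_2)/2$, and note that $|\bar x-x_0|=|\Delta_2x|/2$. This gives
\[
|w(x_1)+w(x_2)-2w(x_0)|\le2K|\Delta_1x/2|^\beta+K|\Delta_2x|\le2K\psi(\bx).\tag*{\qed}
\]

\subsection{Proof of Lemma~\ref{le:eb}}

By the polar decomposition, every $Y\in\R^{n\times2n}$ equals $(YY^T)^{1/2}U$ for some $U$ with $UU^T=I$. Any two such matrices $U$ differ by an orthogonal factor on the right, which proves (i).

For (ii), take $\sigma:=a^{1/2}U$ and put $\epsilon:=\|YY^T-a\|$. Operator monotonicity of the square root gives
\[
(YY^T)^{1/2}\preceq(a+\epsilon I)^{1/2}\preceq a^{1/2}+\sqrt\epsilon\,I,
\]
and the same holds with $YY^T$ and $a$ exchanged. Hence $|Y-\sigma|=|(YY^T)^{1/2}-a^{1/2}|\le\sqrt{n\epsilon}$. \qed

\section{Proof of Theorem~\ref{th:imp}}

We first extend \eqref{eq:set} to triples that are not collinear.

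\begin{lemma}\label{le:off}
Let $\cY$ be $(\beta,L)$-smooth. Then $\cY$ is $L$-Lipschitz in the Hausdorff distance. Moreover, for every triple $\bx$ and every $y_0\in\cY(x_0)$, there are $y_i\in\cY(x_i)$, $i=1,2$, with
\[
|\Delta_1y|\le L|\Delta_1x|,\qquad|\Delta_2y|\le2L\psi(\bx).
\]
\end{lemma}

\begin{proof}
If $|h|\le1$, then \eqref{eq:set} gives $|y_+-y|\le\frac L2(|h|+|h|^\beta)\le L|h|$. Cut a segment into pieces of length at most $1$. It follows that for all $x,x'$ and $y\in\cY(x)$, there is $y'\in\cY(x')$ with $|y-y'|\le L|x-x'|$.

Now let $\bar x:=(x_1+x_2)/2$, and choose $\bar y\in\cY(\bar x)$ with $|\bar y-y_0|\le L|\Delta_2x|/2$. Apply \eqref{eq:set} to $\bar y$ with $h=\Delta_1x/2$. We obtain $|\Delta_1y|\le L|\Delta_1x|$ and $|\Delta_2y|\le L|\Delta_1x|^\beta+L|\Delta_2x|\le2L\psi(\bx)$.
\end{proof}

The next lemma is the tripling argument of \cite{IL}, in a form that also serves for Theorem~\ref{th:two}.

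\begin{lemma}[Three-point Comparison]\label{le:cmp}
Let $\beta\in(1,2]$, $L\ge1$ and $R\ge0$, and let $F$ be continuous. Let $u$ be a bounded continuous viscosity solution of $\partial_tu+\lambda u=F(x,Du,D^2u)$ on $[0,T]\times\R^n$, with $[u(0,\cdot)]_\beta<\infty$. Suppose that for all $t\in(0,T)$, all $\kappa>0$, all triples $\bx$, and all jets
\[
(\tau_0,p_0,X_0)\in\overline{\mathcal P}^{2,-}u(t,x_0),\qquad(\tau_i,p_i,X_i)\in\overline{\mathcal P}^{2,+}u(t,x_i)\quad(i=1,2),
\]
there are $y_i=(\sigma_i,b_i,f_i)$, $i=0,1,2$, such that, with $w_i:=(\sigma_i,b_i)$:
\begin{enumerate}[label={\rm(C\arabic*).},leftmargin=3.2em]
\item $|w_i|\le L$, \ $|\Delta_1w|\le L|\Delta_1x|$, \ $|\Delta_2w|\le L\psi(\bx)$, \ and \ $\Delta_2f\le R\psi(\bx)$.
\item $F(x_0,p_0,X_0)\ge\ell(y_0;p_0,X_0)-\kappa$, \ and \ $F(x_i,p_i,X_i)\le\ell(y_i;p_i,X_i)$ for $i=1,2$.
\end{enumerate}
Then $[u(t,\cdot)]_\beta\le M(t)$ on $[0,T]$, where $M'=(7L^2-\lambda)M+R$ and $M(0)=[u(0,\cdot)]_\beta$.
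\end{lemma}

\begin{proof}
\emph{The test function.} Fix $\delta,\eta>0$ and $0<\epsilon<\eta/(5L^2T^2)$. Put
\[
\psi_\delta:=(\delta^2+\psi^2)^{1/2},\qquad\chi(\bx):=\sum_{i=0}^2(1+|x_i|^2)^{1/2},\qquad
\varphi(t,\bx):=M(t)\psi_\delta+\epsilon\chi+\frac\eta{T-t}.
\]
Since $\beta>1$, the function $\varphi$ is $C^2$ in $\bx$. Also $M\ge0$. We claim that
\[
\Psi(t,\bx):=u(t,x_1)+u(t,x_2)-2u(t,x_0)-\varphi(t,\bx)\le0\quad\text{on }[0,T)\times\R^{3n}.
\]
The lemma then follows by sending $\epsilon$, $\eta$ and $\delta$ to zero in this order, and by continuity at $t=T$.

Suppose that the claim fails. Since $u$ is bounded and $\Psi(0,\cdot)<0$, the function $\Psi$ attains a positive maximum at some $(t,\bx)$ with $0<t<T$. Let $H:=D_\bx^2\varphi(t,\bx)$. We apply the parabolic theorem on sums \cite[Theorem~8.3]{CIL} to $-2u$, $u$ and $u$. Its hypothesis on the time components of the jets holds because $u$ is a solution and $F$ is locally bounded. For each $\kappa>0$, it provides jets as in the statement, with
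\begin{equation}\label{eq:sums}
\Delta_2\tau=\partial_t\varphi,\qquad(-2p_0,p_1,p_2)=D_\bx\varphi,\qquad\diag(-2X_0,X_1,X_2)\preceq H+\kappa H^2 .
\end{equation}

\emph{The coupled operator.} Take $y_0,y_1,y_2$ as in (C1) and (C2). Let $S\in\R^{3n\times N}$ have the blocks $\sigma_0,\sigma_1,\sigma_2$ stacked in this order. For a function $\phi$ of $\bx$, put
\[
\cL\phi:=\tfrac12\tr(S^TD^2\phi\,S)+(b_0,b_1,b_2)\cdot D\phi,
\]
evaluated at the maximum point. Add the subsolution inequalities at $x_1$ and $x_2$, and subtract twice the supersolution inequality at $x_0$. By (C1), (C2) and \eqref{eq:sums},
\begin{equation}\label{eq:main}
\partial_t\varphi+\lambda\big(u(t,x_1)+u(t,x_2)-2u(t,x_0)\big)\le\cL\varphi+R\psi+\kappa\big(2+\tfrac32L^2\|H\|^2\big).
\end{equation}
The Hessian of $q\mapsto|q|^{2\beta}$ is at most $12|q|^{2\beta-2}I$. Hence (C1) gives
\begin{align*}
\cL(\psi^2)&\le6|\Delta_1x|^{2\beta-2}|\Delta_1\sigma|^2+4|\Delta_1x|^{2\beta-1}|\Delta_1b|+|\Delta_2\sigma|^2+2|\Delta_2x|\,|\Delta_2b|\\
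&\le(7L^2+6L)\psi^2\le13L^2\psi^2 .
\end{align*}
By concavity of the square root, $\cL\psi_\delta\le\cL(\psi^2)/(2\psi_\delta)\le7L^2\psi_\delta$. Moreover, $\cL\chi\le3(L^2/2+L)\le5L^2$.

\emph{The contradiction.} Since $\Psi(t,\bx)>0$, the left side of \eqref{eq:main} is at least $(M'+\lambda M)\psi_\delta+\eta/T^2$. Insert the above bounds and let $\kappa\to0$. We find
\[
(M'+\lambda M)\psi_\delta+\eta/T^2\le(7L^2M+R)\psi_\delta+5L^2\epsilon .
\]
By the equation for $M$, this says that $\eta/T^2\le5L^2\epsilon$, contrary to the choice of $\epsilon$.
\end{proof}

To prove Theorem~\ref{th:imp}, let $F(x,p,X):=\inf_{y\in\cK(x)}\ell(y;p,X)$. This function is continuous, because $\cK$ is bounded and Lipschitz. Given the jets, choose $y_0\in\cK(x_0)$ that attains $F(x_0,p_0,X_0)$ up to $\kappa$. Then choose $y_1$ and $y_2$ by Lemma~\ref{le:off}. Conditions (C1) and (C2) hold with $2L$ in place of $L$ and with $R=2L$. Solving the equation for $M$ gives the stated bound. \qed

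\section{Proof of Theorem~\ref{th:root}}

Fix $x$ and $h=\rho e$ with $|e|=1$ and $\rho>0$. Every factor satisfies $|\sigma|^2=\tr a\le nK$. If $\rho>1$, any choice of $\sigma_\pm$ therefore satisfies \eqref{eq:set}, so we assume that $\rho\le1$. By Lemma~\ref{le:eb}(i), it is enough to prove \eqref{eq:set} for one element of $\Sigma(a(x))$. Indeed, the resulting triple can be multiplied on the right by any orthogonal matrix.

\subsection{Step 1: Restore positivity of the Taylor polynomial}

Let $T(t)=a_0+a_1t+a_2t^2+a_3t^3$ be the Taylor polynomial of $t\mapsto a(x+te)$ at $0$. We take it of degree $2$, so that $a_3=0$, if $2\beta\le3$, and of degree $3$ otherwise. Then
\begin{equation}\label{eq:taylor}
\|a_j\|\le K,\qquad\|a(x+te)-T(t)\|\le K|t|^{2\beta}\quad\text{for all }t\in\R .
\end{equation}
Put $r:=\rho^{2-\beta}$, $G:=(a_0+r^2I)^{1/2}$ and $\mu:=102K^2$. Define
\[
P(t):=T(t)+K\rho^{2\beta-2}t^2I+\mu t^4G^{-2}.
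\]

\begin{claim}\label{cl:pos}
We have $P(t)\succeq0$ for all $t\in\R$, and $\|P(\pm\rho)-a(x\pm h)\|\le104K^2\rho^{2\beta}$.
\end{claim}

\begin{proof}
The second assertion follows from \eqref{eq:taylor}, since $\|G^{-2}\|\le r^{-2}$ and $\rho^4/r^2=\rho^{2\beta}$.

For the first, fix a unit vector $v$ and let $\omega:=v^Ta_0v\in[0,K]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
v^TG^{-2}v\ge\frac1{v^TG^2v}=\frac1{\omega+r^2}.
\end{equation}

\emph{Case 1: $\omega\le r^2$.} By considering $|t|\le\rho$ and $|t|\ge\rho$ separately, we see that
\[
|t|^{2\beta}\le\rho^{2\beta-2}t^2+r^{-2}t^4 .
\]
By \eqref{eq:cs}, we have $\mu\,v^TG^{-2}v\ge\mu/(2r^2)\ge K/r^2$. Hence \eqref{eq:taylor} gives
\[
v^TP(t)v\ge v^TT(t)v+K|t|^{2\beta}\ge v^Ta(x+te)v\ge0 .
\]

\emph{Case 2: $\omega>r^2$.} The function $t\mapsto v^Ta(x+te)v$ is nonnegative, and its second derivative is at most $K$. Thus $\omega+t\,v^Ta_1v+Kt^2/2\ge0$ for all $t$. This gives Glaeser's inequality \cite{Gl}, $|v^Ta_1v|\le\sqrt{2K\omega}$. Put $s:=\sqrt{K/\omega}\,|t|$. Using \eqref{eq:cs} and $\omega\le K$, we obtain
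\begin{align*}
v^TP(t)v&\ge\omega-\sqrt{2K\omega}\,|t|-Kt^2-K|t|^3+\frac{\mu t^4}{2\omega}\\
&\ge\omega\big(1-\sqrt2\,s-s^2-s^3+51s^4\big).
\end{align*}
If $s\le1/3$, then $\sqrt2\,s+s^2+s^3<1$. If $s\ge1/3$, then $\sqrt2\,s+s^2+s^3\le(27\sqrt2+12)s^4\le51s^4$. In both cases the right side is nonnegative.
\end{proof}

\subsection{Step 2: Factor along the line}

By Claim~\ref{cl:pos} and Fact~\ref{fa:fr}, we have $P=QQ^T$, where $Q(t)=A+tB+t^2C$ and $A,B,C\in\R^{n\times2n}$. The coefficients of $1$, $t^4$ and $t^2$ give
\begin{equation}\label{eq:coef}
AA^T=a_0,\qquad CC^T=\mu G^{-2},\qquad BB^T+AC^T+CA^T=a_2+K\rho^{2\beta-2}I .
\end{equation}
In particular, $A\in\Sigma(a(x))$.

\begin{claim}\label{cl:coef}
We have $\rho^2|C|\le10.1\sqrt n\,K\rho^\beta$ and $|B|\le5\sqrt n\,K$.
\end{claim}

\begin{proof}
The first bound follows from $|C|^2=\mu\tr G^{-2}\le n\mu/r^2$, since $\rho^2/r=\rho^\beta$ and $\sqrt\mu\le10.1K$.

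For the second, \eqref{eq:coef} gives $|G^{-1}A|^2=\tr(G^{-1}a_0G^{-1})\le n$ and $|GC|^2=n\mu$. Therefore
\[
|\tr(AC^T)|=\big|\tr\big(G^{-1}A\,(GC)^T\big)\big|\le|G^{-1}A|\,|GC|\le n\sqrt\mu .
\]
Taking the trace of the last identity in \eqref{eq:coef}, we get $|B|^2\le2nK+2n\sqrt\mu\le25nK^2$.
\end{proof}

\subsection{Step 3: Return to exact factors}

By Lemma~\ref{le:eb}(ii) and Claim~\ref{cl:pos}, there are $\sigma_\pm\in\Sigma(a(x\pm h))$ with
\[
|\sigma_\pm-Q(\pm\rho)|\le10.2\sqrt n\,K\rho^\beta .
\]
Now $Q(\rho)+Q(-\rho)-2A=2\rho^2C$ and $Q(\rho)-Q(-\rho)=2\rho B$. Claim~\ref{cl:coef} and $\rho^\beta\le\rho$ then give
\[
|\sigma_++\sigma_--2A|\le41\sqrt n\,K\rho^\beta,\qquad|\sigma_+-\sigma_-|\le31\sqrt n\,K\rho .
\]
These are the two inequalities in \eqref{eq:set}. \qed

\section{Proof of Proposition~\ref{pr:sharp}}

Fix a smooth function $\zeta\ge0$ with compact support in $(-1,1)$ and $\zeta(0)=1$. With $r_j:=4^{-j}$, let
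\[
\gamma(z_1):=\sum_{j\ge1}r_j^\beta\,\zeta\Big(\frac{z_1-2r_j}{r_j}\Big),\qquad a^\pm(z):=\diag\big(0,\gamma(z_1)^2\big).
\]
The summands are supported in the disjoint intervals $(r_j,3r_j)$. Hence $\gamma^2$ is the sum of their squares.

Write $2\beta=k+\theta$ with $k$ an integer and $\theta\in(0,1]$. The derivatives of order at most $k$ of the $j$th square are $O(r_j^\theta)$, so $\gamma^2\in C^k$ with bounded derivatives. The $k$th derivatives of the squares have uniformly bounded $\theta$-H\"older seminorms, and any two points meet at most two of the supports. Thus $a^\pm\in\cC^{2\beta}$.

Equation \eqref{eq:hjb} now reads $\partial_tu=\frac12\gamma(z_1)^2\partial_{z_2}^2u-|\sin z_2|$. With a scalar Brownian motion $W$, its solution is
\[
u(t,z)=-\int_0^t\E\big|\sin\big(z_2+\gamma(z_1)W_s\big)\big|\,ds .
\]
Take $z^{(j)}:=(2r_j,0)$ and $h^{(j)}:=(r_j,0)$. Since $\gamma(r_j)=\gamma(3r_j)=0$, we have $u(t,z^{(j)}\pm h^{(j)})=0$. Since $\gamma(2r_j)=r_j^\beta$, the quotient in the proposition equals
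\[
2r_j^{-\beta}\int_0^t\E\big|\sin\big(r_j^\beta W_s\big)\big|\,ds .
\]
By dominated convergence, it tends to $2\int_0^t\E|W_s|\,ds>0$. \qed

\section{Proof of Theorem~\ref{th:two}}\label{app:two}

In this appendix $\beta=2$. The letter $C$ denotes constants that depend only on $n$, $K$, $\lambda$ and $\nu$. For $\varepsilon\in(0,1]$, let $u^\varepsilon$ solve \eqref{eq:hjb} with $a^\alpha_\varepsilon:=a^\alpha+\varepsilon I$ in place of $a^\alpha$. By Fact~\ref{fa:well}, it is a classical solution for $t>0$. Put
\[
m(t):=\sup_{0\le s\le t}[u^\varepsilon(s,\cdot)]_2 .
\]
For fixed $\varepsilon$, the roots $(a^\alpha_\varepsilon)^{1/2}$ are bounded in $\cC^2$, uniformly in $\alpha$. Theorem~\ref{th:imp} therefore shows that $m(t)$ is finite. We will bound it independently of $\varepsilon$.

\subsection{Step 1: Bound the Hessian from below}

\begin{claim}\label{cl:low}
For $0<s\le t$, we have $|\partial_tu^\varepsilon(s,\cdot)|\le C$ and $D^2u^\varepsilon(s,\cdot)\succeq-C(1+m(t))I$.
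\end{claim}

\begin{proof}
Since $g\in\cC^2$, the functions $g+Cs$ and $g-Cs$ are a supersolution and a subsolution when $C$ is large. Hence $|u^\varepsilon(s,\cdot)-g|\le Cs$. The equation is autonomous, so comparison with time shifts gives $|\partial_tu^\varepsilon|\le C$. If $\lambda>0$, comparison with constants gives $|u^\varepsilon|\le K+K/\lambda$. In all cases, $\lambda|u^\varepsilon|\le C$.

By Lemma~\ref{le:semi}(i), we have $|Du^\varepsilon|\le m(t)$ and $Y:=4m(t)I-D^2u^\varepsilon\succeq0$ at time $s$. For every $\alpha$, the equation gives
\[
\tfrac12\tr(a^\alpha_\varepsilon D^2u^\varepsilon)\ge\partial_tu^\varepsilon+\lambda u^\varepsilon-b^\alpha\cdot Du^\varepsilon-f^\alpha\ge-C(1+m(t)).
\]
Thus $\tr(a^\alpha_\varepsilon Y)\le C(1+m(t))$. Let $\xi$ be a unit eigenvector for the largest eigenvalue of $Y$. Then $Y\succeq\|Y\|\xi\xi^T$, so (B2) yields
\[
\nu\|Y\|\le\sup_\alpha\tr(a^\alpha_\varepsilon Y)\le C(1+m(t)).\qedhere
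\]
\end{proof}

\subsection{Step 2: Align the factors up to a positive excess}

\begin{claim}\label{cl:exc}
Let $a=a^\alpha_\varepsilon$. For every triple $\bx$, there are $\sigma_0\in\Sigma(a(x_0))$ and $\sigma_1,\sigma_2\in\R^{n\times2n}$ with
\[
|\sigma_i|\le C,\qquad|\Delta_1\sigma|\le C|\Delta_1x|,\qquad|\Delta_2\sigma|\le C\psi(\bx),
\]
such that $E_i:=\sigma_i\sigma_i^T-a(x_i)$ satisfies $0\preceq E_i\preceq C\psi(\bx)I$ for $i=1,2$.
\end{claim}

\begin{proof}
If $|\Delta_1x|>1$, then $\psi(\bx)>1$ and any exact factors will do. Assume that $|\Delta_1x|\le1$.

For $x,h\in\R^n$, consider the quadratic polynomial $P(t):=a(x)+t\,Da(x)h+\frac K2t^2|h|^2I$. Since $Da$ is $K$-Lipschitz,
\[
a(x+th)\preceq P(t)\preceq a(x+th)+Kt^2|h|^2I\qquad\text{for all }t\in\R .
\]
By Fact~\ref{fa:fr}, $P$ has an affine factor. By Lemma~\ref{le:eb}(i), its constant term can be any given $\sigma\in\Sigma(a(x))$. Thus there is a matrix $B$ with
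\begin{equation}\label{eq:aff}
|B|^2=\tfrac12nK|h|^2,\qquad0\preceq(\sigma\pm B)(\sigma\pm B)^T-a(x\pm h)\preceq K|h|^2I .
\end{equation}

Choose any $\sigma_0\in\Sigma(a(x_0))$, and let $\bar x:=(x_1+x_2)/2$. Apply \eqref{eq:aff} at $x_0$ with $h=\bar x-x_0$, and then Lemma~\ref{le:eb}(ii). This gives $\bar\sigma\in\Sigma(a(\bar x))$ with $|\bar\sigma-\sigma_0|\le C|\Delta_2x|$.

Next, apply \eqref{eq:aff} at $\bar x$ with $\sigma=\bar\sigma$ and $h=\Delta_1x/2$. Set $\sigma_1:=\bar\sigma+B$ and $\sigma_2:=\bar\sigma-B$. Then $\Delta_1\sigma=2B$ and $\Delta_2\sigma=2(\bar\sigma-\sigma_0)$. All the bounds follow, because $|\Delta_1x|^2\le\psi(\bx)$.
\end{proof}

\subsection{Step 3: Close the estimate}

Fix $t_0\ge0$ and $\bar\tau>0$. We verify the hypotheses of Lemma~\ref{le:cmp} for $u^\varepsilon$ on $[t_0,t_0+\bar\tau]$. By Claim~\ref{cl:low}, we have $D^2u^\varepsilon\succeq-\Gamma I$ in the interior of this interval, where $\Gamma:=C(1+m(t_0+\bar\tau))$. The matrices in the superjets of a classical solution dominate its Hessian. Hence $X_1,X_2\succeq-\Gamma I$.

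Choose $\alpha$ that attains the infimum at $(x_0,p_0,X_0)$ up to $\kappa$, and take $\sigma_i$ and $E_i$ from Claim~\ref{cl:exc}. With $E_0:=0$, define
\[
y_i:=\Big(\sigma_i,\ b^\alpha(x_i),\ f^\alpha(x_i)+\tfrac\Gamma2\tr E_i\Big),\qquad i=0,1,2 .
\]
For $i=1,2$, we have $E_i\succeq0$ and $X_i\succeq-\Gamma I$. Therefore
\[
\tr\big(a^\alpha_\varepsilon(x_i)X_i\big)=\tr(\sigma_i\sigma_i^TX_i)-\tr(E_iX_i)\le\tr(\sigma_i\sigma_i^TX_i)+\Gamma\tr E_i .
\]
This proves (C2). By Claim~\ref{cl:exc} and Lemma~\ref{le:semi}(ii), condition (C1) holds with $L=C_1$ and $R=C_2(1+m(t_0+\bar\tau))$. Here $C_1\ge1$ and $C_2$ depend only on $n$, $K$, $\lambda$ and $\nu$. Lemma~\ref{le:cmp} now gives
\[
m(t_0+\bar\tau)\le e^{7C_1^2\bar\tau}\Big(m(t_0)+C_2\bar\tau\big(1+m(t_0+\bar\tau)\big)\Big).
\]
Choose $\bar\tau$ so that $e^{7C_1^2\bar\tau}\le2$ and $C_2\bar\tau\le1/4$. Since $m(t_0+\bar\tau)$ is finite, we obtain
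\[
m(t_0+\bar\tau)\le4m(t_0)+1 .
\]
As $m(0)\le2K$, iteration gives $m(t)\le Ce^{Ct}$, uniformly in $\varepsilon$.

By Lemma~\ref{le:semi}(i) and Claim~\ref{cl:low}, the functions $u^\varepsilon$ satisfy the bounds of the theorem. They are therefore locally uniformly bounded and equicontinuous. By stability and uniqueness (Fact~\ref{fa:well}), they converge locally uniformly to $u$ as $\varepsilon\to0$. The bounds pass to the limit in the sense of distributions. \qed

\end{document}
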